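\documentclass[leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Uone}{\mathrm{U}(1)}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
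\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\SF}{sf}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{$G_2$--instantons from spectral flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a generic tamed $G_2$--structure on a closed simply-connected $7$--manifold with $b_2>0$ carries irreducible unobstructed $G_2$--instantons on infinitely many bundles, for every compact connected semisimple structure group. For a class of twisted connected sums we also prove that the torsion-free structures with infinitely many irreducible $\SO(3)$--instantons are dense in an entire connected component of the moduli space.
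\end{abstract}

\section{Introduction}

Throughout, $Y$ is a closed, oriented, simply-connected $7$--manifold. We describe a $G_2$--structure $\phi$ on $Y$ by its $4$--form $\psi:=*\phi$, which we always assume to be closed.

\begin{definition}
A connection $A$ on a $G$--bundle over $Y$ is a \textbf{$G_2$--instanton} if $F_A\wedge\psi=0$. Every orthogonal representation $V$ of $G$ then gives a self-dual elliptic complex
\[
\Omega^0(V)\xrightarrow{\rd_A}\Omega^1(V)\xrightarrow{\psi\wedge\rd_A}\Omega^6(V)\xrightarrow{\rd_A}\Omega^7(V)
\]
of forms with values in the associated bundle. We write $H^i_A(V)$ for its cohomology. The instanton is \textbf{irreducible} if $H^0_A(\fg)=0$ and \textbf{unobstructed} if $H^1_A(\fg)=0$.
\end{definition}

Donaldson and Thomas \cite{DT} proposed to count $G_2$--instantons. It has remained unclear how much there is to count. On compact manifolds with holonomy $G_2$, the published irreducible examples known to us, other than flat connections and the Levi-Civita connection, come from gluing. They live on resolutions of orbifolds \cite{W13,Platt,Gutwein} or on twisted connected sums. In the latter case the gluing theorem is due to S\'a Earp and Walpuski \cite{SW}, the first example to Walpuski \cite{W16}, and a second one to Menet, Nordstr\"om and S\'a Earp \cite{MNS}. Each construction applies to particular manifolds, and only to metrics near a degenerate limit.

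Our main result does not refer to any construction of $Y$. Its setting is the one that Donaldson and Segal \cite[Section 3]{DS} proposed for the count. We need only the following part of their taming condition.

\begin{definition}
We say that $\psi$ is \textbf{tamed} if there is a closed $3$--form $\phi'$ such that $\eta\wedge\eta\wedge\phi'<0$ for every non-zero $\eta\in\Lambda^2T^*Y$ with $\eta\wedge\psi=0$.
\end{definition}

This is an open condition, and a torsion-free structure satisfies it with $\phi'=\phi$. Let $\cT$ be the space of tamed $\psi$ in a fixed cohomology class, with the $C^\infty$ topology. A property is \textbf{generic} if it holds on a countable intersection of open dense sets.

\begin{theorem}\label{Thm_Generic}
Suppose that $b_2(Y)>0$. For generic $\psi\in\cT$ and every non-trivial compact connected semisimple Lie group $G$, infinitely many non-isomorphic $G$--bundles over $Y$ carry an unobstructed $G_2$--instanton with holonomy group $G$.
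\end{theorem}

These instantons are irreducible. The theorem applies to arbitrarily small exact perturbations of every torsion-free $\psi$ on such a $Y$; for example, on the manifold used in \cite{W16}, which has $b_2=1$. Our second result concerns the torsion-free structures themselves.

\begin{theorem}\label{Thm_TCS}
Let $(Y,\phi_T)$ be a twisted connected sum of building blocks $f_\pm\colon Z_\pm\to\mathbf P^1$. Suppose that $f_+$ has a reducible fibre, and that a fibre of $f_-$ has an irreducible component $D$ with $D^3\neq0$. For $T\gg1$, let $\cM$ be the connected component of $\phi_T$ in the space of torsion-free $G_2$--structures. Then the structures which carry infinitely many inequivalent irreducible $G_2$--instantons on $\SO(3)$--bundles are dense in $\cM$.
\end{theorem}

\begin{remark}
The block which Kovalev and Lee \cite{KL} associate with a non-symplectic involution $\iota$ of a $K3$ surface $\Sigma$ has reducible fibres containing $D=\Sigma/\iota$. By adjunction, $D^3=K_D^2=10-b_2(D)$. Thus Theorem~\ref{Thm_TCS} applies to every matched pair of such blocks unless $b_2(D)=10$ for both. The simplest case is a pair of double planes, where $D=\mathbf P^2$.
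\end{remark}

\begin{remark}
The structures in Theorem~\ref{Thm_Generic} have torsion in general. We do not prove that the instantons in Theorem~\ref{Thm_TCS} are unobstructed. The method says nothing when $b_2(Y)=0$.
\end{remark}

The proofs start from the instanton on a line bundle $\cL$ and its Chern--Simons invariant of degree seven (Section~\ref{Sec_Abelian}). If this invariant changes along a path of $G_2$--structures, however short, then the deformation operator twisted by $\cL^k$ has spectral flow of order $k^4$. This forces irreducible instantons to bifurcate from reducible ones (Section~\ref{Sec_Bifurcation}), and Baire's theorem lets us use infinitely many $k$ at once. Section~\ref{Sec_TCS} proves a general criterion for torsion-free structures, Theorem~\ref{Thm_Abstract}, and verifies it for twisted connected sums. Section~\ref{Sec_Paths} shows that along a generic path in $\cT$ the bifurcating branches contain unobstructed instantons.

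Several of these ideas have precedents. Ball and Oliveira \cite{BO} observed homogeneous $G_2$--instantons on Aloff--Wallach spaces merging with abelian ones, and the corresponding bifurcation of flat connections underlies the work of Boden and Herald \cite{BH}. Asymptotic spectral flow was introduced by Taubes \cite{Taubes}; see also Savale \cite{Savale}. Combining an asymptotic formula with Baire's theorem is the strategy of Irie \cite{Irie} for closed Reeb orbits and of Irie, Marques and Neves \cite{IMN} for minimal hypersurfaces.

\section{Abelian instantons}\label{Sec_Abelian}

Fix a Hermitian line bundle $\cL$ with $x:=c_1(\cL)\neq0\in H^2(Y;\R)$, and let $\psi$ be tamed. If $a\in\Omega^1(Y)$ and $\psi\wedge\rd a=0$, then $\int\rd a\wedge\rd a\wedge\phi'=0$ forces $\rd a=0$, so $a$ is exact. Hence $H^1(\R)=0$. By duality and ellipticity, every closed $6$--form can be written as $\psi\wedge\rd a$, and
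\begin{equation}\label{Eq_Exact}
\|\rd a\|_{L^2}\lesssim\|\psi\wedge\rd a\|_{L^2}.
\end{equation}
It follows that $x$ has a unique closed representative $F$ with $F\wedge\psi=0$. It depends smoothly on $\psi$, and $-2\pi iF$ is the curvature of an unobstructed instanton on $\cL$. By the taming condition, $F^2$ is non-zero wherever $F$ is, and $x^2\neq0$.

Fix a closed form $F_0$ representing $x$, write $F=F_0+\rd a$, and set
\[
\cs(\psi):=\int_Ya\wedge(F^3+F^2\wedge F_0+F\wedge F_0^2+F_0^3).
\]
This is independent of the choice of $a$. Along a path of tamed structures we have $\psi\wedge\rd\dot a=-\dot\psi\wedge F$. Therefore, if $c$ is a $1$--form with $\psi\wedge\rd c=F^3$, then
\begin{equation}\label{Eq_Variation}
\frac{\rd}{\rd s}\cs(\psi_s)=4\int_Y\dot a\wedge F^3=-4\int_Y\dot\psi\wedge F\wedge c.
\end{equation}

We will use several times that $\psi$ restricts on any hyperplane to $\sigma=\frac12\omega^2$ with $\omega$ non-degenerate, so that $\sigma\wedge\cdot\colon\Lambda^1\to\Lambda^5$ is an isomorphism there.

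\begin{prop}\label{Prop_NonConstant}
The function $\cs$ is not constant on any non-empty open subset of $\cT$.
\end{prop}

\begin{proof}
Suppose it is constant on an open set $O$. Then \eqref{Eq_Variation} vanishes for all exact $\dot\psi$, so $F\wedge\rd c=0$. At a point where $F^3\neq0$, multiplication by $F$ is injective on $2$--forms. This would give $\rd c=0$ and hence $F^3=0$ there. Thus $F^3$ vanishes identically for all $\psi\in O$, and so $F^2\wedge\rd\dot a=0$ for every exact $\dot\psi$.

Choose a point $y$ and a function $t$ with $\rd t\wedge F^2\neq0$ at $y$. Given a $3$--form $\beta$ supported near $y$, choose a $1$--form $v$ with $\rd t\wedge(\psi\wedge v+\beta\wedge F)=0$. Take $\dot\psi=\rd(\sin(nt)\beta)$. Then $\psi\wedge\rd(\dot a-\sin(nt)v)$ is bounded as $n\to\infty$, and \eqref{Eq_Exact} gives
\[
\rd\dot a=n\cos(nt)\,\rd t\wedge v+O(1)\quad\text{in }L^2.
\]
Hence $\rd t\wedge F^2\wedge v=0$. But $F$ has rank at least four on $\ker\rd t$ at $y$, so $F\wedge\cdot\colon\Lambda^3\to\Lambda^5$ is onto on this hyperplane. The restriction of $v$ to it is therefore arbitrary, a contradiction.
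\end{proof}

\section{Spectral flow and bifurcation}\label{Sec_Bifurcation}

In this section $(\psi_s)_{s\in[0,1]}$ is a smooth path of tamed structures, whose cohomology class may vary, with
\[
\cs(\psi_1)\neq\cs(\psi_0).
\]
We equip $\cL$ with a smooth path of $\psi_s$--instantons. For an instanton $A$, the operator
\[
L(\xi,b):=\bigl(\rd_A^*b,\ \rd_A\xi+*(\psi\wedge\rd_Ab)\bigr)
\]
on $(\Omega^0\oplus\Omega^1)(V)$ is self-adjoint and elliptic, with kernel $H^0_A(V)\oplus H^1_A(V)$. Dimensions and the spectral flow $\SF$ are counted over $\R$.

\subsection{Asymptotic spectral flow}

\begin{prop}\label{Prop_SF}
Let $\cE$ be a Hermitian vector bundle of rank $r$ with a smooth path of $\psi_s$--instantons, and let $L_s$ be the above operator for $\cE\otimes\cL^n$. As $n\to\infty$, we have $\dim\ker L_s=O(n^{7/2})$ and
\[
\SF(L_s)=\pm\frac{rn^4}{12}\bigl(\cs(\psi_1)-\cs(\psi_0)\bigr)+O(n^{7/2}).
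\]
\end{prop}

\begin{proof}
The symbol of $L_s$ is Clifford multiplication on the spinor bundle $\R\oplus T^*Y$. Up to sign, $L_s$ therefore differs from the twisted Dirac operator by an endomorphism which is bounded independently of $n$.

We use the estimate of Cheeger and Gromov \cite{CG}, extended to Dirac operators in \cite{Ram}. Fix $s$ and multiply the metric by $n$. The manifold and the bundle $\cE\otimes\cL^n$ then have bounded geometry uniformly in $n$, and the volume is $O(n^{7/2})$. The local heat kernel expansion of the rescaled Dirac operator $\cD$ has uniform remainders. Together with the cancellation theorem of Bismut and Freed \cite[Theorem 2.4]{BF}, it gives
\[
\Tr e^{-\cD^2}\lesssim n^{7/2}\quad\text{and}\quad|\Tr\cD e^{-t\cD^2}|\lesssim t^{1/2}n^{7/2}\quad\text{for }t\le1.
\]
In the formula $\eta(\cD)=\pi^{-1/2}\int_0^\infty t^{-1/2}\Tr\cD e^{-t\cD^2}\,\rd t$, the range $t\ge1$ contributes at most $\Tr e^{-\cD^2}$. Hence $\eta=O(n^{7/2})$. Moreover, the unscaled Dirac operator has $O(n^{7/2})$ eigenvalues in $[-\sqrt n,\sqrt n]$. This bounds $\dim\ker L_s$, and shows that replacing $L_s$ by the Dirac operator changes the spectral flow by $O(n^{7/2})$.

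By the Atiyah--Patodi--Singer theorem \cite{APS}, the complex spectral flow of the Dirac operator is $\pm\int_{[0,1]\times Y}\hat A\wedge\mathrm{ch}(\cE\otimes\cL^n)$, up to the $\eta$--invariants and kernel dimensions at the two ends. This integral equals
\[
\frac{rn^4}{24}\int_{[0,1]\times Y}(F+\rd s\wedge\dot a)^4+O(n^3).
\]
The assertion now follows from \eqref{Eq_Variation}.
\end{proof}

\subsection{Bifurcation from reducible instantons}\label{Sec_Levi}

Let $G$ be compact, connected and semisimple. Choose a maximal torus and a simple root $\alpha$, and let $C$ be the common kernel of the other simple roots. Its identity component is a circle, which we identify with $\Uone$ so that $\alpha$ has positive weight. Let $H$ be the centraliser of this circle. Then $G':=[H,H]$ is semisimple of rank one less than $G$, the map $G'\times\Uone\to H$ is a finite covering, and $C$ is the centraliser of $H$. Sorting the positive roots by their $\alpha$--coefficient gives
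\[
\fg=\fh\oplus\fm_1\oplus\fm_2\oplus\cdots,
\]
where $\fm_j$ is a complex representation of $H$ on which $C$ acts by $\alpha^j$. The centre of $G$ is $C\cap\ker\alpha$.

Suppose we are given a smooth path of unobstructed $\psi_s$--instantons with holonomy $G'$. Combined with the instantons on $\cL^k$, $k\geq1$, these give unobstructed instantons $A_s$ with holonomy $G'\times\Uone$. Let $E_k$ be the induced $G$--bundle. For $G=\SO(3)$ the group $G'$ is trivial, $E_k=\R\oplus\cL^k$, and $\fm_j=0$ for $j\ge2$.

\begin{prop}\label{Prop_Bifurcation}
Let $k\gg1$. Suppose that there is no $s$ for which both $H^1_{A_s}(\fm_1)$ and $H^1_{A_s}(\bigoplus_{j\ge2}\fm_j)$ are non-zero. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] For some $s$, the bundle $E_k$ carries infinitely many inequivalent $\psi_s$--instantons with holonomy $G$.
\item[(b)] For all $s$ in some non-empty open interval, $E_k$ carries a $\psi_s$--instanton with holonomy $G$.
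\end{enumerate}
\end{prop}

That spectral flow causes bifurcation in variational problems is well known \cite{FPR}. Here the Hessians might be degenerate for all $s$, so we also use the circle action.

\begin{proof}
\emph{Step 1: the variational problem.}
Let $L_s$ act on $\fg$--valued pairs $(\xi,b)$ with $\xi$ orthogonal to the one-dimensional space $H^0_{A_s}(\fg)$. It is invertible on the $\fh$--valued pairs. The sets of $s$ at which it has kernel in $\fm_1$, respectively in $\bigoplus_{j\ge2}\fm_j$, are compact and disjoint. Cover the first by finitely many disjoint closed intervals which miss the second, and whose end points other than $0$ and $1$ lie in neither. By Proposition~\ref{Prop_SF} applied to $\fm_1$, one of these intervals, $I=[s_-,s_+]$, satisfies
\begin{equation}\label{Eq_LargeFlow}
|\SF(L_s:s\in I)|>\dim\ker L_{s_-}+\dim\ker L_{s_+}.
\end{equation}

On a Sobolev space of high order consider the $C$--invariant functional
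\[
f_s(\xi,b):=\int_Y\psi_s\wedge\bigl\langle b\wedge(\tfrac12\rd_{A_s}b+\tfrac16[b\wedge b])\bigr\rangle+\langle\rd_{A_s}\xi,b\rangle_{L^2}.
\]
Its Hessian at $0$ is $L_s$. Its critical points solve
\[
\rd_{A_s}^*b=0\quad\text{and}\quad\rd_{A_s}\xi+*(\psi_s\wedge F_{A_s+b})=0.
\]
The Bianchi identity gives $\rd_{A_s+b}^*\rd_{A_s}\xi=0$. For small $b$, pairing with $\xi$ shows that $\xi=0$. So small critical points are instantons.

\step{Step 2: small non-zero critical points have holonomy $G$, uniformly in $s\in I$.}
Consider critical points $0\neq b_n\to0$ of $f_{s_n}$, with $s_n$ convergent. Since $L_s$ is invertible on the complement of $\fm_1$, the $\fm_1$--component of $b_n$ is non-zero for large $n$. By the slice theorem, the stabiliser of $A_{s_n}+b_n$ in the gauge group is the stabiliser of $b_n$ in $C$. It is therefore the centre of $G$.

After passing to a subsequence, the holonomy algebras $\fk_n$ converge to a subalgebra $\fk$. By the Ambrose--Singer theorem, $\fk\supset\fh$. Choose $X_n\in\fk_n$ converging to a regular element of the Cartan subalgebra $\mathfrak t\subset\fh$. The orthogonal projections onto $\ker\mathrm{ad}\,X_n$ preserve $\fk_n$ and converge to the projection onto $\mathfrak t\subset\fk$. Hence $\fk_n$ has maximal rank for large $n$. A connected subgroup of maximal rank is the identity component of the centraliser of its own centre \cite{BdS}. The centre of the holonomy group lies in the stabiliser, so it is central in $G$. Thus the holonomy group is $G$.

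\step{Step 3: Morse theory.}
Suppose that (a) and (b) both fail. Since gauge orbits are closed, Step 2 shows that $0$ is an isolated critical point of each $f_s$, $s\in I$. Moreover, for $s$ in a dense set $S\subset I$, it is the only critical point in a ball of fixed radius.

For an isolated critical point $0$ of a smooth function $f$ on $\R^m$ with $f(0)=0$, the critical groups are the local homology groups of $\{f\le0\}$ at $0$, with rational coefficients. We use three standard facts about them \cite{GM}, \cite[Chapter 8]{MW}.
\begin{itemize}
\item Their Euler characteristic is the local degree of $\nabla f$.
\item They equal those of the Lyapunov--Schmidt reduction of $f$ to the kernel of the Hessian, shifted by the Morse index.
\item They are unchanged by a $C^1$--small perturbation of $f$ for which $0$ remains the only critical point in a fixed ball.
\end{itemize}

The reduction of $f_s$ to $\ker L_s$ is invariant under $\Uone$, which acts without non-zero fixed vectors. Its gradient therefore has local degree one, so some critical group is non-zero. Let $e(s)$ be the lowest degree of such a group. Then $0\le e(s)\le\dim\ker L_s$.

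Given $s_0\in I$, choose $\delta>0$ such that $L_{s_0}$ has no non-zero eigenvalue in $[-\delta,\delta]$. For $s$ near $s_0$, reduce $f_s$ to the sum of the eigenspaces of $L_s$ with eigenvalues in $(-\delta,\delta)$. This gives a smooth family of functions on a finite-dimensional ball. The lowest non-zero critical group has degree $\mu(s)+e(s)$, where $\mu(s)$ is the number of eigenvalues in $(-\delta,0)$. For $s\in S$ close to $s_0$ we conclude that $\mu(s)+e(s)=e(s_0)$. That is, the spectral flow from $s_0$ to $s$ is $e(s)-e(s_0)$.

Cover $I$ by such neighbourhoods, and pass from one to the next through points of $S$. The spectral flow over $I$ comes out as $e(s_+)-e(s_-)$, contradicting \eqref{Eq_LargeFlow}.
\end{proof}

\section{Torsion-free structures}\label{Sec_TCS}

\subsection{A criterion}

\begin{theorem}\label{Thm_Abstract}
Let $\cM$ be a connected component of the space of torsion-free $G_2$--structures on $Y$. Suppose that, for some $\cL$, the function $\cs$ is not constant on $\cM$. Let $O\subset\cM$ be open and non-empty. Then for every $k\gg1$ some structure in $O$ carries an irreducible instanton on $\R\oplus\cL^k$. Moreover, some structure in $O$ carries infinitely many inequivalent irreducible instantons on $\SO(3)$--bundles.
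\end{theorem}

\begin{proof}
The function $\cs$ is invariant under isotopies, because $i_vF\wedge F^3=0$ for every vector field $v$. By \cite[Theorem 10.4.4]{Joyce}, the torsion-free structures modulo isotopy form a manifold with local coordinate $[\phi]\in H^3(Y;\R)$. The local families in that theorem come from the implicit function theorem in H\"older spaces, applied to an equation whose only non-linearity is the real analytic map $\phi\mapsto\psi$. They are therefore real analytic in $[\phi]$, and so are $F$ and $\cs$. Consequently, $O$ contains a smooth path $(\psi_s)$ along which the derivative of $\cs$ is nowhere zero.

Proposition~\ref{Prop_Bifurcation} with $G=\SO(3)$ applies to every subinterval of this path, and gives the first assertion. If (a) ever occurs, we are done. Otherwise, for each $N$, the set of $s$ for which some $\R\oplus\cL^k$ with $k\ge N$ carries an irreducible instanton contains an open dense set. By Baire's theorem these sets have a common point. The bundles are distinguished by $p_1=k^2x^2$.
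\end{proof}

\subsection{Twisted connected sums}

We recall what we need from \cite{Kovalev,CHNP}; see also \cite[Section 2]{SW}. A building block is a smooth projective $3$--fold $Z$ with a fibration $f\colon Z\to\mathbf P^1$ whose fibre $\Sigma$ over $\infty$ is a smooth anticanonical $K3$ surface, subject to some topological conditions. The complements $V_\pm:=Z_\pm\setminus\Sigma_\pm$ carry asymptotically cylindrical Calabi--Yau structures $(\omega_\pm,\Omega_\pm)$ \cite{HHN}. On $Y_\pm:=S^1\times V_\pm$, with coordinate $\theta_\pm$ on the circle, we have
\[
\psi_\pm=\tfrac12\omega_\pm^2-\rd\theta_\pm\wedge\operatorname{Im}\Omega_\pm.
\]
The manifold $Y$ is obtained by truncating $Y_\pm$ at distance $T$ and gluing, so that $\theta_\mp$ becomes the coordinate on the circle in the end $\R_+\times S^1\times\Sigma_\pm$ of $V_\pm$. For $T\gg1$ it has a torsion-free structure $\phi_T$, which differs from the given ones by $O(e^{-\delta T})$ in $C^{0,\alpha}$ for some $\delta>0$.

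\begin{proof}[Proof of Theorem~\ref{Thm_TCS}]
Let $D_+$ be a component of a reducible fibre of $f_+$, and let $D_-:=D$. Take $x$ Poincar\'e dual to $[S^1\times D_+]+[S^1\times D_-]$. Every harmonic $4$--form $\gamma$ is the derivative of $\psi$ along a path of torsion-free structures \cite[Sections 10.3 and 10.4]{Joyce}. By \eqref{Eq_Variation} and Theorem~\ref{Thm_Abstract}, it suffices to find one with $\int\gamma\wedge F\wedge c\neq0$. We write $\approx$ for equality up to an error whose $L^2$--norm decays exponentially in $T$.

\step{Step 1: a family of $1$--forms.}
Let $\rho$ be an exponentially decaying $6$--form on $V_\pm$. The Poisson equation $\frac12\omega_\pm^2\wedge\rd\rd^cu=\rho$ has a solution which, up to an exponentially decaying term, is a multiple of the cylindrical coordinate; the multiple is a fixed non-zero constant times $\int\rho$ \cite[Proposition 2.7]{HHN}, \cite[Section 2.2]{JW}. Thus $\rd^cu$ converges exponentially to $\kappa_\pm(\int\rho)\,\rd\theta_\mp$, with $\kappa_\pm\neq0$. This limit extends to a closed form on $Y_\mp$. Cutting off the error in the neck, we obtain a bounded $1$--form $a(\rho)$ on $Y$ which equals $\rd^cu$ on $Y_\pm$ and $\kappa_\pm(\int\rho)\,\rd\theta_\mp$ on $Y_\mp$, up to errors that are exponentially small in $C^1$.

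\step{Step 2: the forms $F$ and $c$.}
Let $\zeta_\pm$ be a compactly supported closed $(1,1)$--form on $V_\pm$ dual to $D_\pm$. Step 1 with $\rho_\pm=-\frac12\omega_\pm^2\wedge\zeta_\pm$ gives exponentially decaying primitive $(1,1)$--forms $F_\pm=\zeta_\pm+\rd\rd^cu_\pm$. By Stokes' theorem, $\int F_-^3=D_-^3$. The divisor $D_+$ meets another component of its fibre in a curve, so its class is not a multiple of $[\Sigma_+]$. It is therefore non-zero in $H^2(V_+;\R)$, and $F_+\neq0$.

The form $\tilde F:=\zeta_++\zeta_-+\rd a(\rho_+)+\rd a(\rho_-)$ represents $x$ and satisfies $\psi_T\wedge\tilde F\approx0$. For torsion-free structures the constant in \eqref{Eq_Exact} is universal, because
\[
0=\int\rd a\wedge\rd a\wedge\phi=2\|\pi_7\rd a\|^2-\|\pi_{14}\rd a\|^2.
\]
Hence $F\approx\tilde F$. Interior estimates for harmonic forms bound $F$ pointwise, uniformly in $T$, so also $F^3\approx\tilde F^3$.

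Set $\tilde c:=a(F_+^3)+a(F_-^3)$. Then $\psi_T\wedge\rd\tilde c\approx F^3$, and thus $\rd c\approx\rd\tilde c$. The metric on $Y$ is $O(T)$--bi-Lipschitz to a fixed one. So every exact form has a primitive whose $L^2$--norm is larger by at most a fixed power of $T$. We can therefore choose $c\approx\tilde c$.

\step{Step 3: the form $\gamma$.}
On $Y_+$, the form $\omega_+\wedge F_+$ and its Hodge dual $-\rd\theta_+\wedge F_+$ are closed and decay exponentially. On the end they have exponentially decaying primitives. Cutting these off gives closed forms $\tilde\gamma$ and $\tilde\chi$ on $Y$, supported in $Y_+$, with $*\tilde\gamma\approx\tilde\chi$. Let $\gamma$ be the harmonic representative of $[\tilde\gamma]$. Since
\[
\|\tilde\gamma-\gamma\|^2=\int(\tilde\gamma-\gamma)\wedge(*\tilde\gamma-\tilde\chi),
\]
we have $\gamma\approx\tilde\gamma$.

A $7$--form pulled back from $V_+$ vanishes, so only $a(F_-^3)$ contributes to the limit
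\[
\lim_{T\to\infty}\int_Y\gamma\wedge F\wedge c=\kappa_-D_-^3\int_{Y_+}\omega_+\wedge F_+^2\wedge\rd\theta_+.
\]
This is non-zero, because $\omega_+\wedge F_+^2=-|F_+|^2\vol_{V_+}$.
\end{proof}

\section{Unobstructed instantons}\label{Sec_Paths}

Proposition~\ref{Prop_Bifurcation} leaves open that the new instantons are all obstructed, or all lie over a single value of $s$. The following excludes this along generic paths. It also supplies the hypothesis of that proposition.

\begin{prop}\label{Prop_Paths}
A generic path in $C^\infty([0,1],\cT)$ has the following properties. Let $s\in(0,1)$, let $G$ be compact and connected, and let $A$ be a $\psi_s$--instanton with holonomy $G$.
\begin{enumerate}
\item[(1)] If $G$ is semisimple, then for some $s'$ arbitrarily close to $s$ the same bundle carries an unobstructed $\psi_{s'}$--instanton with holonomy $G$.
\item[(2)] If $A$ is unobstructed, and $V_1$, $V_2$ are representations with no non-zero fixed vectors and no common irreducible summand, then $H^1_A(V_1)=0$ or $H^1_A(V_2)=0$.
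\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{Thm_Generic}]
Fix a norm on $H^4(Y;\R)$. Let $\mathcal U(G,N)\subset\cT$ be the set of $\psi$ admitting an unobstructed instanton with holonomy $G$ on a bundle $E$ with $|p_1(\fg_E)|>N$. It is open, by the implicit function theorem and the Ambrose--Singer theorem. There are countably many $G$, so it suffices to show that it is dense. We use induction on the rank of $G$.

Let $O\subset\cT$ be open and non-empty, and let $G'$ be as in Section~\ref{Sec_Levi}. After shrinking $O$, there is a smooth family of unobstructed instantons with holonomy $G'$ parametrised by $O$. This is trivial if $G$ has rank one, and follows from the induction hypothesis otherwise. By Proposition~\ref{Prop_NonConstant}, $O$ contains a path with $\cs(\psi_1)\neq\cs(\psi_0)$. After perturbing it and shortening it slightly, we may assume that the conclusions of Proposition~\ref{Prop_Paths} hold at all of its points.

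By part (2), applied to $G'\times\Uone$, the hypothesis of Proposition~\ref{Prop_Bifurcation} holds for every $k$. So for $k\gg1$ the bundle $E_k$ carries an instanton with holonomy $G$ somewhere along the path. By part (1) it carries an unobstructed one over some point of $O$. Finally, $p_1(\fg_{E_k})$ is a fixed class plus a fixed non-zero multiple of $k^2x^2$, and $x^2\neq0$. Hence $O$ meets $\mathcal U(G,N)$.
\end{proof}

The rest of this section proves Proposition~\ref{Prop_Paths}. As in the arguments of Freed and Uhlenbeck \cite{FU} and Wendl \cite{Wendl}, a degeneracy which survives all perturbations satisfies a pointwise identity. We vary this identity repeatedly until it becomes contradictory.

\subsection{Triples}

Fix an auxiliary metric on $Y$ and an invariant inner product on $\fg$. Let $V$ be a representation of $G$ with an invariant symmetric form $B_V$ which is definite, of either sign, on each isotypic component. We use the double extension \cite{MR}
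\[
\fk:=\fg\oplus V\oplus\fg.
\]
This Lie algebra is graded in degrees $0,1,2$. The first summand acts in the natural way, and the bracket of $v,v'\in V$ is given by $\langle[v,v'],X\rangle=B_V(Xv,v')$. It has the invariant symmetric form
\[
B\bigl((X,v,Z),(X',v',Z')\bigr):=\langle X,Z'\rangle+B_V(v,v')+\langle Z,X'\rangle.
\]
A $G$--connection $A$ and forms $a\in\Omega^1(V)$, $c\in\Omega^1(\fg)$ make up a $\fk$--connection $\bA=(A,a,c)$ with curvature
\[
\bF=\bigl(F_A,\ \rd_Aa,\ \rd_Ac+\tfrac12[a\wedge a]\bigr).
\]

\begin{definition}
We call $\bA$ a \textbf{triple} over $\psi_s$ if $\psi_s\wedge\bF=0$ and $\rd_A^*a=\rd_A^*c=0$. It is \textbf{stationary} if
\[
\int_Y\dot\psi_s\wedge\tau=0,\quad\text{where}\quad\tau:=B_V(a\wedge\rd_Aa)+2\langle c\wedge F_A\rangle.
\]
\end{definition}

\begin{lemma}\label{Lem_Key}
For a generic path the following holds. If $(A,a,c)$ is a stationary triple over $\psi_s$ with $s\in(0,1)$, the holonomy of $A$ is $G$, and $V^G=0$, then $a=0$. If moreover $G$ is semisimple, then $c=0$.
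\end{lemma}

\begin{proof}[Proof of Proposition~\ref{Prop_Paths}]
We represent classes in $H^1_A$ by coclosed forms. For $a\in H^1_A(V)$ the form $\psi\wedge[a\wedge a]$ is $\rd_A$--closed. So $(A,a)$ extends to a triple if and only if this form pairs trivially with $H^1_A(\fg)$.

For (2), suppose that $a_i\in H^1_A(V_i)$ are both non-zero. Using positive forms on $V_i$, extend them to triples $(A,a_i,c_i)$. By Lemma~\ref{Lem_Key}, $\int\dot\psi\wedge\tau_i\neq0$. Give $V_1\oplus V_2$ the form $B_{V_1}\oplus\pm B_{V_2}$. Then $(A,a_1+ta_2,c_1\pm t^2c_2)$ is a triple with $\tau=\tau_1\pm t^2\tau_2$. It is stationary for a suitable sign and $t$, a contradiction.

For (1), we may assume that $H^1_A(\fg)\neq0$. Lemma~\ref{Lem_Key} with $V=0$ shows that $c\mapsto\int\dot\psi\wedge\langle c\wedge F_A\rangle$ is injective on $H^1_A(\fg)$. So this space is spanned by a single element $a$, and near $(s,A)$ the moduli space parametrised by the path is a transversely cut out curve, tangent to $(0,a)$. Differentiating the instanton equation twice along the curve and pairing with $a$ gives
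\[
s''\int\dot\psi\wedge\langle a\wedge F_A\rangle=-\int\psi\wedge\langle a\wedge[a\wedge a]\rangle.
\]
If the right-hand side vanished, $(A,a)$ would extend to a triple with $V=\fg$. Adding a multiple of $a$ to $c$ would make it stationary, which is impossible. Hence $s''\neq0$. At the nearby points of the curve $s'\neq0$, so these are unobstructed. They still have holonomy $G$.
\end{proof}

\subsection{Identities satisfied by stationary triples}

We need a version of Sard's theorem which makes no transversality assumption.

\begin{lemma}\label{Lem_Sard}
Let $\cP$ be open in a separable Fr\'echet space and $\mathcal X$ open in a separable Hilbert space. Let $\Phi$ be a smooth map from $\cP\times\mathcal X$ to a separable Hilbert space, which is $C^1$ with respect to a continuous norm on $\cP$. Suppose that $\partial_x\Phi$ has finite-dimensional kernel and closed image at every zero. Then, for generic $p$, we have $\im\partial_p\Phi\subset\im\partial_x\Phi$ at every zero $(p,x)$.
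\end{lemma}

\begin{proof}
By separability it suffices to treat a single direction $\gamma$ in $\cP$, and to work near a given zero. Solving the component of $\Phi=0$ in $\im\partial_x\Phi$ by the implicit function theorem reduces us to the case where $x$ lies in a finite-dimensional ball. If $\partial_\gamma\Phi\notin\im\partial_x\Phi$ at some point, then the same holds for the map $\Phi_m$ formed by the first $m$ components of $\Phi$, for some $m$. So the bad parameters lie in the projections of countably many sets of the form
\[
\{(p,x,l):\Phi_m=0,\ l\cdot\partial_x\Phi_m=0,\ l\cdot\partial_\gamma\Phi_m=1\},
\]
with $x$ and $l\in\R^m$ confined to compact balls. Each projection is relatively closed. Restrict to a line $p+t\gamma$. Near the above set, $\{l\cdot\Phi_m=0\}$ is a smooth hypersurface in $(t,x,l)$--space, and the points of the set are critical points of $t$ on it. By Sard's theorem the projection meets the line in a null set. It is therefore nowhere dense.
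\end{proof}

Fix a chart with coordinates $(t,x)\in\R\times\R^6$ containing the box $[-1,1]^7$, and trivialise the bundle over it. Let $\sigma$ be the restriction of $\psi_s$ to a slice $\{t=\mathrm{const}\}$. A closed $3$--form $\beta$ on $\R^6$ defines a vector field $X_\beta$ on the space of $\fk$--connections over the slice by
\begin{equation}\label{Eq_X}
\sigma\wedge X_\beta(\bA)=-\beta\wedge\bF.
\end{equation}
These are the Hamiltonian vector fields of \cite[Section 3.3]{DS}. They act as derivations on differential polynomials in $\bA$.

\begin{lemma}\label{Lem_Identities}
For a generic path, every stationary triple satisfies
\begin{equation}\label{Eq_Identities}
X_{\beta_m}\cdots X_{\beta_1}B(\bF\wedge\bF)=0
\end{equation}
on every slice of the box, for all $m\ge0$ and all closed polynomial $3$--forms $\beta_i$.
\end{lemma}

\begin{proof}
There are countably many choices of $G$, the bundle and $(V,B_V)$ up to isomorphism, and we may take the $\beta_i$ from a countable basis. By the slice theorem and the Lindel\"of property, every connection can be put in Coulomb gauge relative to one of countably many reference connections. So we fix all these data and impose the Coulomb condition on $A$. The equations for triples then have injective symbol, and Lemma~\ref{Lem_Sard} applies in Sobolev spaces of high order. The parameter is the path and the unknown is $(s,\bA)$. Let $\Theta$ denote the linearisation in the unknown.

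\step{The case $m=0$.}
By Lemma~\ref{Lem_Sard}, for each exact $4$--form $\gamma$ there is a pair $(\hat s,b)$ with
\[
\psi\wedge\rd_\bA b+(\gamma+\hat s\dot\psi)\wedge\bF=0.
\]
The form $e:=(0,a,2c)$ has $\rd_\bA e=(0,\rd_Aa,2\rd_Ac+[a\wedge a])$, so $\psi\wedge\rd_\bA e=0$. Also $B(e\wedge\bF)=\tau$ and $\rd\tau=B(\bF\wedge\bF)$. Pairing the equation with $e$ and using stationarity gives $\int\gamma\wedge\tau=0$ for all exact $\gamma$. Hence $B(\bF\wedge\bF)=0$.

\step{The induction step.}
Let $P$ be the left-hand side of \eqref{Eq_Identities}. It involves only the restrictions of $\psi_s$ and $\bA$ to the slices. We show that, for a generic path, $P=0$ on the box implies $X_\beta P=0$ on the box. Apply Lemma~\ref{Lem_Sard} with $P=0$ added to the equations. If $\gamma$ is exact and restricts to zero on the slices of the box, we obtain $u=(\hat s,b)$ with
\[
\Theta u=-(\gamma\wedge\bF,0)\quad\text{and}\quad P'(u)=0.
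\]
Here $P'$ is the linearisation of $P$, and the second entry refers to the gauge conditions.

Let $\kappa$ be a cut-off function supported in the chart and equal to one near the box. Set $\chi_\epsilon:=\chi((t-t_0)/\epsilon)$, where $\chi$ is a bump function with $\chi(0)=1$, and take $\gamma=\rd(\chi_\epsilon\kappa\beta)$. Let $v$ be the $1$--form orthogonal to $\rd t$ which restricts to $X_\beta(\bA)$ on the slices. Write
\[
u=(0,\chi_\epsilon\kappa v)+w_\epsilon+k_\epsilon\quad\text{with}\quad k_\epsilon\in\ker\Theta,\quad w_\epsilon\perp\ker\Theta.
\]
In $\Theta w_\epsilon$ the terms containing the derivative of $\chi_\epsilon$ cancel, by \eqref{Eq_X} and because $v\perp\rd t$. So $\Theta w_\epsilon$ is $\chi_\epsilon$ times a fixed smooth form, and all its $x$--derivatives are $O(\epsilon^{1/2})$ in $L^2$. The elliptic estimate gives $w_\epsilon=O(\epsilon^{1/2})$ in $W^{1,2}$. Commuting $x$--derivatives with $\Theta$ and using interior estimates gives the same bound for all $x$--derivatives of $w_\epsilon$ near the box. These derivatives therefore tend to zero uniformly. Hence
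\[
\chi_\epsilon X_\beta P+P'(k_\epsilon)=-P'(w_\epsilon)\to0
\]
uniformly on the box. Since $\chi_\epsilon\to0$ in $L^2$, so does $P'(k_\epsilon)$. The latter lies in a fixed finite-dimensional space of smooth forms, so it tends to zero uniformly. Evaluating at $t=t_0$ gives $X_\beta P=0$.
\end{proof}

\subsection{An algebraic lemma}

Let $\ff=\bigoplus_{n\geq1}\ff_n$ be the free Lie algebra on $W:=\R^6$, with basis $e_1,\dots,e_6$. Given a $\fk$--connection on an open subset of $W$, substituting $\nabla_u$ for $u\in W$ turns each $Q\in[\ff,\ff]$ into a $\fk$--valued function, which we also denote by $Q$. For example, $[v,[u,u']]$ becomes $\nabla_v\bF(u,u')$.

\begin{lemma}\label{Lem_Algebra}
If $\sigma\wedge\bF=0$ and all the identities \eqref{Eq_Identities} hold on an open subset of $W$, then $B(Q,Q')=0$ there for all $Q,Q'\in[\ff,\ff]$.
\end{lemma}

\begin{proof}
We use induction on the weight $w=\deg Q+\deg Q'\geq 4$. Assume that all pairings of weight less than $w$ vanish identically. Differentiating them allows us to move derivatives from one side of a pairing of weight $w$ to the other. So it suffices to prove that
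\begin{equation}\label{Eq_Goal}
B(Q,[u_3,u_4])=0\quad\text{for}\quad Q=[v_1,\dots[v_{w-4},[u_1,u_2]]\dots]
\end{equation}
at an arbitrary point, which we take to be $0$. Fix a non-zero $\lambda\in W^*$ vanishing on $u_1,\dots,u_4$. In Steps 1 and 2, $\sigma$ stands for its value at $0$, and $\beta$ is constant.

\step{Step 1: the linearised identities.}
Set $\mathbf e:=\sum e_i\,\rd x^i$ and $\mathbf F:=\frac12[\mathbf e\wedge\mathbf e]$. Define $r\in\ff_2$ and a derivation $D_\beta$ of $\ff$, of degree one, by
\[
\sigma\wedge\mathbf F=r\vol\quad\text{and}\quad\sigma\wedge D_\beta\mathbf e=-\beta\wedge\mathbf F.
\]
The Jacobi identity gives $D_\beta r=0$. Let $\fa$ be the quotient of $[\ff,\ff]$ by the ideal of $\ff$ generated by $r$. It is a right module over the enveloping algebra $U\ff$ via $Q\cdot u:=\lambda(u)Q-[u,Q]$. Write $T_iQ:=Q\cdot e_i$ and set
\[
M:=\fa\otimes_{U\ff}(U\ff\otimes W)=\fa\otimes W,
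\]
graded by the degree in $\fa$. The element $Q\otimes u$ stands for the expression $B(Q,b(u))$ in a variation $b$ of $\bA$. The module structure records the rule $B(Q,\nabla_iy)=\partial_iB(Q,y)-B(\nabla_iQ,y)$, with $\partial_i$ replaced by $\lambda_i$.

Linearisation is the map $\delta\colon\ff\to U\ff\otimes W$ with $\delta u=1\otimes u$ and $\delta[R,R']=R\,\delta R'-R'\,\delta R$. For $p=Q\otimes Q'\in[\ff,\ff]^{\otimes2}$ put $\delta p:=Q\otimes\delta Q'+Q'\otimes\delta Q\in M$. Define $\theta_\beta\colon M\to M$ by
\[
\theta_\beta(Q\otimes\delta R):=D_\beta Q\otimes\delta R+Q\otimes\delta D_\beta R
\]
for $R\in W$. By induction on the degree, the formula then holds for all $R\in\ff$. Hence $\theta_\beta\delta p=\delta D_\beta p$, and $\theta_\beta$ preserves $\cC:=\fa\otimes\delta r$.

Let $\cR\subset M$ be spanned by $\cC$ and all $\delta(D_{\beta_m}\cdots D_{\beta_1}p_0)$, where $p_0\in\ff_2^{\otimes2}$ is a component of $\mathbf F\wedge\mathbf F$. It is invariant under all $\theta_\beta$. The map $g\colon M\to\fa$, $Q\otimes u\mapsto Q\cdot u$, sends $Q\otimes\delta R$ to $[Q,R]$ for $R\in[\ff,\ff]$. So $g$ vanishes on $\cR$.

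For $\mu\in W^*$, let $m_\beta(\mu)\in\mathrm{End}(W)$ be the transpose of the map $b\mapsto b'$ given by $\sigma\wedge b'=-\beta\wedge\mu\wedge b$. Define $\nu(\mu)\in W$ by $\sigma\wedge\mu\wedge b=b(\nu(\mu))\vol$. Both are linear in $\mu$, and substituting $T_i$ for $\mu_i$ gives
\[
\theta_\beta=D_\beta\otimes1+m_\beta(T)\quad\text{and}\quad\cC=\nu(T)\fa.
\]
The maps $m_\beta(\lambda)$ take values in $\ker\lambda$ and kill $\nu(\lambda)$. So they act on the four-dimensional space $\Pi:=\ker\lambda/\R\nu(\lambda)$.

\step{Step 2: leading terms.}
Since $g(\cR)=0$, the degree $n$ parts of the elements of $\cR\cap M_{\ge n}$ lie in $\fa_n\otimes\ker\lambda$. Let $\cR_n\subset\fa_n\otimes\Pi$ be their image. It is invariant under all $m_\beta(\lambda)$.

These maps generate $\mathrm{End}(\Pi)$. Indeed, choose linear coordinates with $\lambda=\rd x_1$ and $\omega=\rd x_1\wedge\rd y_1+\omega'$, where $\omega'$ is a symplectic form on $\R^4$. For $\beta=\rd y_1\wedge\eta$ with $\eta\in\Lambda^2(\R^4)^*$, the map on $\Pi^*=(\R^4)^*$ is given by $\omega'\wedge b'=\eta\wedge b$. This yields all endomorphisms which are self-adjoint for the symplectic form. For a splitting into two orthogonal symplectic planes, they include both projections, and either off-diagonal block can be prescribed. So they generate. It follows that
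\[
\cR_n=\fq_n\otimes\Pi
\]
for a subspace $\fq_n\subset\fa_n$.

The leading terms of $\delta p_0$ include the cyclic sums of $[u,u']\otimes u''$ for $u,u',u''\in\ker\lambda$. Choosing $u''$ outside the span of $u$, $u'$ and $\nu(\lambda)$ shows that $[u,u']\in\fq_2$.

We claim that $[W,\fq_n]\subset\fq_{n+1}$. Choose a complex structure $J$ compatible with $\omega$, and let $\beta$ be the imaginary part of $\rd z_1\wedge\rd z_2\wedge\rd z_3$ in unitary coordinates. Then $m_\beta(\mu)$ is a cross product with $\mu^\sharp$, and
\[
m_\beta(\mu)^2u=-|\mu|^2u+\mu(u)\mu^\sharp+\langle J\mu^\sharp,u\rangle J\mu^\sharp.
\]
Here $J\mu^\sharp$ is a constant multiple of $\nu(\mu)$. On $\fa_{\ge n}/\fa_{\ge n+2}$ the operators $T_i$ and $D_\beta$ commute, so we may substitute $T$ for $\mu$. Apply the result to $E\in\cR\cap M_{\ge n}$, with degree $n$ part $E_n$. The second term vanishes because $g(E)=0$, and the third lies in $\cC$. As $|T|^2=|\lambda|^2-2\,\mathrm{ad}\,\lambda^\sharp$ on this quotient, we get
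\[
(\theta_\beta^2+|\lambda|^2)E\equiv2\bigl(\mathrm{ad}\,\lambda^\sharp\otimes1+D_\beta\otimes m_\beta(\lambda)\bigr)E_n\mod\cC+M_{\ge n+2}.
\]
Thus, for $Q\in\fq_n$ and $0\neq u\in\Pi$,
\[
[\lambda^\sharp,Q]\otimes u+D_\beta Q\otimes m_\beta(\lambda)u\in\fq_{n+1}\otimes\Pi.
\]
The vectors $u$ and $m_\beta(\lambda)u$ are independent, since $m_\beta(\lambda)^2=-|\lambda|^2$ on $\Pi$. Hence $[\lambda^\sharp,Q]\in\fq_{n+1}$. As $J$ varies, the vectors $\lambda^\sharp$ span $W$. This proves the claim. In particular, the element $Q$ in \eqref{Eq_Goal} lies in $\fq_{w-2}$.

\step{Step 3: evaluation.}
Let $\beta_0:=\lambda\wedge\eta$ with $\eta\in\Lambda^2W^*$. Define $\ell\colon M\to\R$ to be zero in degrees other than $w-2$, and in that degree set
\[
\ell(Q\otimes u):=B(Q,D_{\beta_0}u)(0).
\]
This is well defined. Indeed, since $\sigma\wedge\bF=0$, the function $r$ is a combination of components of $\bF$ with coefficients vanishing at $0$. So an element of the ideal generated by $r$ has the same value at $0$ as a combination of elements of lower degree, and the induction hypothesis applies.

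We show that $\ell(\cR)=0$. If $\deg Q=w-2$, then $\ell(Q\otimes\delta r)=\ell(Q\otimes\nu(\lambda))=0$, because $\lambda\wedge\beta_0=0$. If $\deg Q=w-3$, then moving one derivative gives $\ell(Q\otimes\delta r)=B(Q,D_{\beta_0}r)(0)=0$. So $\ell(\cC)=0$.

Now let $p=D_{\beta_m}\cdots D_{\beta_1}p_0$, and let $P$ be the corresponding component of \eqref{Eq_Identities}. By the Leibniz rule, $P$ is a combination, with smooth coefficients, of pairings of weight at most $m+4$, and its part of top weight at $0$ is $p$. Its linearisation is a sum of terms
\[
h(x)\,\partial^IB(Q,b(u))\quad\text{with}\quad|I|+\deg Q\le m+3,
\]
and $\delta p$ is the sum of $h(0)\lambda^IQ\otimes u$ over the terms for which equality holds. Put $j:=m+5-w$. If $j<0$, then $\ell(\delta p)=0$ for degree reasons. Otherwise, insert $b=X_\beta(\bA)$ for the closed form $\beta=\lambda(x)^j\beta_0/j!$. The terms with $\deg Q<w-2$ vanish by the induction hypothesis. The others have $|I|\le j$, and vanish at $0$ unless $|I|=j$ and $\deg Q=w-2$. Therefore $\ell(\delta p)=X_\beta P(0)=0$.

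Finally, let $Q$ be as in \eqref{Eq_Goal}, and set $\Psi:=B(Q,\bF)(0)\in\Lambda^2W^*$. The $1$--form $b(u):=\ell(Q\otimes u)$ satisfies $\sigma\wedge b=-\lambda\wedge\eta\wedge\Psi$. By Step 2 it vanishes on $\ker\lambda$, so it is a multiple of $\lambda$. Hence, on the five-dimensional space $\ker\lambda$, the form $\eta\wedge\Psi$ is a multiple of $\sigma$ for every $\eta$. Multiplication by a non-zero $2$--form on $\R^5$ has rank at least three on $2$--forms. So $\Psi$ vanishes on $\ker\lambda$, which proves \eqref{Eq_Goal}.
\end{proof}

\subsection{Unique continuation}

The last ingredient is a log-convexity argument of Agmon--Nirenberg type; compare \cite[Section 4.3.4]{DK}.

\begin{lemma}\label{Lem_UC}
Let $A$ be an instanton and let $u\in\Omega^1(V)$ satisfy $\psi\wedge\rd_Au=0$. Then every solution of $\rd_A\xi=u$ on a ball extends to a solution on $Y$.
\end{lemma}

\begin{proof}
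A solution is determined by its value at one point, and $Y$ is simply-connected. So it suffices to extend a solution given near a point $y$ to every geodesic ball about $y$ of radius less than the injectivity radius. Extend $\xi$ by solving the equation along rays, and replace $u$ by $u-\rd_A\xi$. Then $u(\partial_r)=0$ and $u$ vanishes near $y$. We must show that $u=0$.

Set $w:=\rd_Au$ and $\dot u:=i_{\partial_r}w$. With norms taken in $L^2$ of the sphere $S_r$, let $h(r):=\|u\|^2$ and $n(r):=\langle u,\dot u\rangle$. On compact intervals of positive radii, $h'=2n+O(h)$. The equation $\psi\wedge w=0$ is equivalent to $*w=-\phi\wedge w$, so $|\rd_A^*w|\lesssim|w|+|u|$. Green's formula then gives
\[
n'=\|w\|^2+O(\|u\|\|w\|+h).
\]
The same algebraic equation gives $(|w|^2-2|\dot u|^2)\vol_{S_r}=-i_{\partial_r}\phi\wedge\langle w\wedge w\rangle$ on $S_r$. Integrating by parts, we find $\|w\|^2=2\|\dot u\|^2+O(\|u\|\|w\|+h)$. Hence $n'=2\|\dot u\|^2+O(\|u\|\|\dot u\|+h)$.

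Where $h>0$, put $N:=n/h$ and $q:=(\|\dot u\|^2/h-N^2)^{1/2}$. Then
\[
N'=2q^2+O(q+|N|+1)\ge-\mathrm{const}\cdot(1+|N|).
\]
So $N$, and with it $(\log h)'$, stays bounded above as $r$ decreases. If $h$ is positive at some radius, it is therefore positive at all smaller positive radii. Since $u$ vanishes near $y$, we have $h=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem_Key}]
By Lemmas~\ref{Lem_Identities} and~\ref{Lem_Algebra}, the values of the elements of $[\ff,\ff]$ span a $B$--isotropic subspace of $\fk$ at each interior point of the box. On some ball $U$ these subspaces form a subbundle. It is preserved by covariant derivatives along the slices. The equation $\psi\wedge\bF=0$ expresses $i_{\partial_t}\bF$ through the restriction of $\bF$ to the slices, so the subbundle contains all values of $\bF$. By the Bianchi identity and commuting derivatives, it is also preserved by $\nabla_t$. By the Ambrose--Singer theorem, the holonomy algebra $\hat\fh$ of $\bA|_U$ is isotropic.

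Let $\fh_U\subset\fg$ be the holonomy algebra of $A|_U$. By Lemma~\ref{Lem_UC} with $u=0$, in any representation of $G$ a vector fixed by $\fh_U$ is fixed by $G$. Applying this to orthogonal projections shows that $\fh_U$--invariant subspaces are $G$--invariant.

The image of $\hat\fh$ in $\fg\ltimes V$ is the holonomy algebra of the affine connection $(A,a)$ on $U$. The translations in it form an invariant $B_V$--isotropic subspace of $V$. This subspace is zero, because $B_V$ is definite on each isotypic component. So the image is the graph of a cocycle $\fh_U\to V$. The Casimir operator of $\fh_U$ is invertible on $V$, so the cocycle is a coboundary. The affine holonomy thus has a fixed point, which means that $a$ is $\rd_A$--exact on $U$. By Lemma~\ref{Lem_UC} it is exact on $Y$. Being coclosed, it vanishes.

Now let $G$ be semisimple. Then $\fh_U$ is an ideal. Its orthogonal complement is fixed by $\fh_U$, and hence by $G$, so $\fh_U=\fg$. Since $a=0$, the algebra $\hat\fh$ lies in $\fg\ltimes\fg$. By isotropy, a translation in $\hat\fh$ is orthogonal to $\fh_U=\fg$, and so it is zero. The argument of the previous paragraph, applied to $(A,c)$, gives $c=0$.
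\end{proof}

This completes the proof of Proposition~\ref{Prop_Paths}, and with it that of Theorem~\ref{Thm_Generic}.

\end{document}
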